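# Automorphisms of large-type Artin groups and the twist conjecture in dimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the automorphisms of every large-type Artin group with connected defining graph and rank at least 3. Vaskou's formula $\mathrm{Out}(A_\Gamma)\cong\mathrm{Aut}(\Gamma)\times\mathbb Z/2$, proved by him for complete graphs, holds exactly when $\Gamma$ has no separating vertex or edge. We obtain analogous results for two-dimensional Artin groups of hyperbolic type with no leaf edge labelled 2. The main step is a proof of the strong twist conjecture for all two-dimensional Artin groups with connected defining graph.

## 1. Introduction

### 1.1 Terminology

An *Artin basis* of a group $A$ is a finite subset $S$ on which $A$ has an Artin presentation. Its graph $\Gamma$ has an edge $\{s,t\}$ labelled $m_{st}$ whenever $m_{st}<\infty$. The label is the length of the shortest braid relation satisfied by $s$ and $t$, as the Coxeter quotient shows. Conjugates of elements of $S$ are *reflections*. Conjugates of the groups $A_{st}=\langle s,t\rangle$ with $m_{st}<\infty$ are *edge groups*. A *leaf* is a vertex of valence one.

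Give an edge labelled $m$ the length $1-1/m$, and write $\ell$ for length. The graph is *two-dimensional* if every cycle has length at least 2. Equivalently, the labels of every triangle satisfy $1/p+1/q+1/r\le 1$. It is moreover of *hyperbolic type* if every cycle has length greater than 2.

We consider two classes of connected graphs with at least three vertices.

* **(L)** Large type: all labels are at least 3.
* **(H)** Two-dimensional of hyperbolic type, with no leaf on an edge labelled 2.

**Twists.** Let $\Gamma$ be two-dimensional. A *pivot* $J$ is one of the following:

* a vertex $\{a\}$, with $\Delta_J=a$ and $N(J)=\{a\}\cup\{b:m_{ab}=2\}$;
* an edge $\{a,b\}$ with label $m\ge3$, with $\Delta_J=aba\cdots$ ($m$ letters) and $N(J)=J$.

Conjugation by $\Delta_J$ permutes $N(J)$. In the first case $N(J)$ spans a star, because no triangle has two labels 2.

Let $U$ be a union of components of $\Gamma-N(J)$. A *twist* replaces $U$ by $\Delta_J^kU\Delta_J^{-k}$. The result is again an Artin basis [BMMN]. The edges of its graph $\Gamma^*$ are the pairs $\Delta_J^kf\Delta_J^{-k}$ for edges $f$ meeting $U$, together with the remaining edges of $\Gamma$. The resulting identification $A_\Gamma\cong A_{\Gamma^*}$ is a *twist isomorphism*.

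Call $\Gamma$ *twistless* if no $N(J)$ separates it. In large type this means that there is no separating vertex and no separating edge.

**Inversions.** Let $\Gamma_{\ge3}$ be $\Gamma$ with the edges labelled 2 deleted and all vertices kept. An *inversion* is an automorphism of one of two kinds, fixing all generators not mentioned:

* invert all generators in one component of $\Gamma_{\ge3}$;
* send $b\mapsto(aba)^{-1}$, where $b$ is a leaf joined to $a$ by an even label at least 4.

### 1.2 Previous results

The following are the strongest results I know. They are recalled from memory, without a literature search.

* Crisp [Cr] found generators for the isomorphisms between connected, large-type, *triangle-free* Artin groups.
* Vaskou solved the isomorphism problem in large type [V1]. In the source paper [V2] he proved $\mathrm{Out}(A_\Gamma)\cong\mathrm{Aut}(\Gamma)\times\mathbb Z/2$ for *complete* graphs in (L).
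* Huang, Osajda and Vaskou [HOV] extended this formula to large-type graphs with a *twistless hierarchy terminating in twistless stars*.
* For *labels at least 6*, Blufstein, Martin and Vaskou [BMV] characterised finiteness of $\mathrm{Out}(A_\Gamma)$. They also found generators when there is no separating vertex.
* Jones [J] proved that $\mathrm{Out}(A_\Gamma)$ has type VF for connected large-type graphs that are triangle-free or have labels at least 6. He conjectured that the required rigidity holds throughout large type.
* Jones, Mangioni and Sartori [JMS] reduced the strong form of the twist conjecture of [BMMN] to graphs without separating vertices.

### 1.3 New results

**Theorem A.** *Let $\Gamma$ belong to (L) or (H). Then $\mathrm{Out}(A_\Gamma)$ is finite if and only if $\Gamma$ is twistless. In that case*
$$\mathrm{Aut}(A_\Gamma)\cong A_\Gamma\rtimes\big((\mathbb Z/2)^c\rtimes\mathrm{Aut}(\Gamma)\big),$$
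*where $c$ is the number of components of $\Gamma_{\ge3}$ and $\mathrm{Aut}(\Gamma)$ preserves labels. In particular, for $\Gamma$ in (L), we have $\mathrm{Out}(A_\Gamma)\cong\mathrm{Aut}(\Gamma)\times\mathbb Z/2$ if and only if $\Gamma$ has no separating vertex or edge.*

**Theorem B.** *Let $\Lambda$ and $\Gamma$ both belong to (L), or both to (H). Every isomorphism $A_\Lambda\to A_\Gamma$ is a composite of inversions, twist isomorphisms, a labelled graph isomorphism and an inner automorphism. Consequently $\mathrm{Aut}(A_\Gamma)$ is finitely generated, and $A_\Lambda\cong A_\Gamma$ if and only if the graphs are related by twists.*

**Theorem C (strong twist conjecture in dimension two).** *Let $S$ be an Artin basis of $A$ whose graph is connected and two-dimensional. Every Artin basis of $A$ consisting of $S$-reflections can be transformed into a conjugate of $S$ by finitely many twists.*

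In large type, Theorems A and B need no hypothesis on triangles, hierarchies or the size of the labels. For example, Theorem A covers the triangular prism with all labels 3, which has both triangles and edges lying in no triangle. The last assertion of Theorem B was already known in class (L) by [V1]. Theorem C allows all labels and all Euclidean triangles and squares.

**Sources of ideas.** The incidence graph and the study of its short circuits come from Crisp. Applying Gauss–Bonnet to polygons of standard trees, and putting arrows on flat diagrams, come from [V1, V2, BMV]. Minimising a complexity over a twist class follows Mühlherr and Weidmann [MW], and Step 2 of §5 is in the spirit of Stallings folding. The main new ingredients are a weighted homological minimality condition (§3) and a parity argument that turns it into separation in the defining graph (§4).

## 2. Preliminaries

Throughout, $S$ is an Artin basis of $A$ with connected two-dimensional graph $\Gamma$. We assume $|S|\ge2$, since Theorem C is trivial in rank one. Let $\mathrm{ht}:A\to\mathbb Z$ send each element of $S$ to 1. By van der Lek's theorem [vdL], a subset of an Artin basis generates the Artin group of the subgraph it spans.

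### 2.1 Dihedral groups

For an ordered edge $(s,t)$ with label $m$, put $\Delta=sts\cdots$ ($m$ letters) and
$$\delta=\Delta\ \text{ if } m\ge3,\qquad \delta=t\ \text{ if } m=2.$$

**Lemma 2.1.** *The following hold in $A_{st}$.*

(a) *A nontrivial cyclically reduced word in $\langle s\rangle*\langle t\rangle$ representing 1 has at least $2m$ syllables. If it has exactly $2m$, the cyclic sequence of signs of its exponents changes exactly twice.*

(b) *For $n\neq0$, the centraliser of $s^n$ is free abelian of rank 2, with $s$ part of a basis. If $g^{-1}s^ng\in\langle s'\rangle$ with $s'\in\{s,t\}$, then $g^{-1}sg=s'$, and $g=s^j\delta^k$ for unique $j,k$.*

(c) *If $m\ge3$, then $g^{-1}\{s,t\}g=\{s,t\}$ if and only if $g\in\langle\Delta\rangle$.*

(d) *Every Artin basis $\{a,b\}$ of $A_{st}$ has label $m$. Suppose $m\ge3$ and $a$ is conjugate to $s$ or $t$. Then either $\{a,b\}$ is conjugate to $\{s,t\}$, or $m$ is even and $\{a,(aba)^{-1}\}$ is. In the latter case $\mathrm{ht}(b)=-3$.*

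*Proof.* The case $m=2$ is immediate, so let $m\ge3$.

(a) The bound is due to Appel and Schupp [AS, Lemma 6]. By [MP, Lemma 3.1], a relation with $2m$ syllables is, up to inversion, cyclic permutation and exchanging the letters,
$$s^kw\,s'^{-k}w^{-1},\qquad w=tst\cdots\ (m-1\text{ letters}),\quad s'\in\{s,t\}.$$
This has two sign changes.

(b) The centraliser is $\langle s\rangle\times Z(A_{st})$ [Cr, Lemma 7]. The centre is generated by $\Delta$ for even $m$ and by $\Delta^2$ for odd $m$. Heights give $g^{-1}s^ng=s'^n$. If $s'=s$, then $g$ centralises $s^n$. If $s'=t$, abelianising shows that $m$ is odd, and then $g\Delta^{-1}$ centralises $s^n$. Uniqueness follows from $\langle s\rangle\cap\langle\Delta\rangle=1$.

(c) Conjugation by $\Delta$ permutes $\{s,t\}$. If $g=s^j\Delta^k$ does too, then $s^j$ commutes with $t$, so $j=0$ by (a).

(d) The central quotient is $\mathbb Z/2*\mathbb Z/m$ for odd $m$, and $\mathbb Z*\mathbb Z/(m/2)$ for even $m$. It determines $m$, so $(s,t)\mapsto(a,b)$ is an automorphism. By [GHMR], up to an inner automorphism it is:

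* the identity or $(s,t)\mapsto(s^{-1},t^{-1})$, if $m$ is odd;
* of the form $x\mapsto x^{\pm1}$, $s\mapsto s^{\pm1}x^k$, where $x=st$, if $m$ is even.

The odd case follows from $\mathrm{ht}(a)=1$. In the even case, abelianising forces $a=s$ or $a=s^{-1}x=t$. Replacing $b$ by $(aba)^{-1}$ inverts $ab$, so we may assume $ab=x$. Then $(a,b)$ is $(s,t)$ or $t^{-1}(t,s)t$. ∎

### 2.2 The Deligne complex

The Deligne complex $X$ is the realisation of the poset of cosets $\{g\}$, $g\langle s\rangle$ and $gA_{st}$ with $m_{st}<\infty$. These are its vertices of types 0, 1 and 2. The vertex $gA_{st}$ has *label* $m_{st}$. In the Moussong metric each triangle is Euclidean, with angle $\pi/2$ at its type 1 vertex and $\pi/2m_{st}$ at its type 2 vertex.

By Charney and Davis [CD], $X$ is CAT(0) and $A$ has cohomological dimension at most 2. In particular $A$ is torsion-free. Since $X$ has finitely many shapes of cells, every element of $A$ is elliptic or hyperbolic. If $z$ is hyperbolic, then $\mathrm{Min}(z)=Y\times\mathbb R$. Its centraliser preserves this splitting and acts on $\mathbb R$ by translations [BH, II.6].

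Let $E$ be the subgraph spanned by the vertices of types 1 and 2. The star of $\{g\}$ is the *chamber* $g$. It is a cone over a subdivided copy $g\Gamma\subset E$ of $\Gamma$.

Points outside $E$ have trivial stabiliser. The vertex $g\langle s\rangle$ and all edges of $E$ at it have stabiliser $\langle gsg^{-1}\rangle$. Fixed sets are convex, so an edge group fixes exactly one point. We therefore identify type 2 vertices $v$ with edge groups $G_v$. No edge group properly contains another.

For a reflection $r$, put
$$T_r=\mathrm{Fix}(r),\qquad \mathrm{Ch}(r)=\{g:g^{-1}rg\in S\},\qquad x_r(g)=\langle r\rangle g\quad(g\in \mathrm{Ch}(r)).$$
Thus $x_r(g)$ is the type 1 vertex $g\langle g^{-1}rg\rangle$.

**Lemma 2.2.**

(a) *$T_r$ is a subtree of $E$, convex in $X$, whose type 1 vertices are the $x_r(g)$. Two distinct such trees meet in at most one point, which has type 2.*

(b) *Let $v\in T_r$ have type 2. We can write $v=gA_{st}$ with $r=gsg^{-1}$. The chambers $g'\in\mathrm{Ch}(r)$ with $x_r(g')$ adjacent to $v$ are exactly the $r^jg\delta^k$. The neighbours of $v$ in $T_r$ are the distinct vertices $x_r(g\delta^k)$, $k\in\mathbb Z$.*

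(c) *A nontrivial elliptic element either fixes only one point, of type 2, or is a power of a reflection $r$ and has fixed set $T_r$.*

(d) *There is a function $h_r:\mathrm{Ch}(r)\to\mathbb Z$ with $h_r(r^jg\delta^k)=h_r(g)+j$ for all $v,g$ as in (b).*

*Proof.* The only reflection in $\langle gsg^{-1}\rangle$ is $gsg^{-1}$, by height. Together with convexity, this gives (a). The tree $T_r$ has an edge at $v$, so (b) follows from Lemma 2.1(b).

The same lemma shows that, for $n\ne0$, an edge meeting $T_r$ and fixed by $r^n$ lies in $T_r$. Since $\mathrm{Fix}(r^n)$ is connected, it equals $T_r$. This gives (c).

For (d), fix $v$. The element $\delta$ is the same for all choices of $g$, so the formula for one choice implies it for all. It extends $h_r$ uniquely from the chambers over one neighbour of $v$ to those over all its neighbours. Prescribe $h_r(r^jg_0)=j$ over one type 1 vertex and extend outwards through the tree $T_r$. ∎

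### 2.3 Comparing two bases

**Lemma 2.3.** *Suppose $\{a,b\}\subset A$ is an Artin basis of $\langle a,b\rangle$ with finite label $m$. Then $\langle a,b\rangle$ lies in an edge group if either*

(a) *$m\geq3$ and $z=(ab)^m$ is elliptic, or*

(b) *$a$ and $b$ are elliptic.*

*Proof.* The group $\langle a,b\rangle$ is not cyclic, so it suffices to find a fixed point.

(a) The group centralises $z$, so we are done if $\mathrm{Fix}(z)$ is a point. Otherwise $z$ is a power of a reflection $r$. Then $\langle a,b\rangle$ preserves $T_r$, and so centralises $r$.

The element $ab$ is elliptic with fixed set inside $T_r$, so it fixes a type 2 vertex $v\in T_r$. The centraliser of $r$ in $G_v$ is free abelian with $r$ part of a basis. Hence $(ab)^m\in\langle r\rangle$ implies $ab\in\langle r\rangle$. So $ab$ commutes with $a$, contradicting $m\ge3$.

(b) If $m=2$, commuting elliptic isometries have a common fixed point. If $m\ge3$ and $z$ were hyperbolic, the translation homomorphism from its centraliser to $\mathbb R$ would vanish on $a$ and $b$ but not on $z\in\langle a,b\rangle$. So (a) applies. ∎

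**Lemma 2.4.** *Let $R$ be an Artin basis of $A$ consisting of $S$-reflections, with graph $\Lambda$. Then $\Lambda$ is connected and two-dimensional. The bases $R$ and $S$ have the same reflections and the same edge groups. Every edge of $\Lambda$, as a pair of elements, is conjugate to an edge of $\Gamma$.*

*Proof.* A spherical Artin group of rank 3 contains $\mathbb Z^3$, so $\Lambda$ is two-dimensional.

In the Bass–Serre tree of a free splitting of $A$, each $A_{st}$ fixes a vertex, being noncyclic with nontrivial centre. Each $s\in S$ then fixes exactly one vertex. As $\Gamma$ is connected, $A$ fixes a vertex. Thus $A$ is freely indecomposable and $\Lambda$ is connected.

The conjugacy classes of $S$-reflections correspond bijectively to a basis of $H_1(A)$. The generating set $R$ must meet every class, so the two bases have the same reflections.

By Lemma 2.3(b), applied to both bases, every edge group of either basis lies in an edge group of the other. There are no proper inclusions among the edge groups of one basis, so the two families agree.

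Finally, conjugate an edge $\{a,b\}$ of $\Lambda$ so that $\langle a,b\rangle=A_{st}$. By Lemma 2.2(b), each of $a,b$ is conjugate within $A_{st}$ to $s$ or $t$. If the label is 2 we are done. Otherwise apply Lemma 2.1(d), noting that $\mathrm{ht}(b)=1$. ∎

## 3. Irreducible cycles

Cycles in graphs are embedded, and sums of closed walks are taken modulo 2. A cycle is *irreducible* if it is not a sum of strictly shorter cycles.

Our graphs have finitely many edge lengths. By induction on length, every cycle is a sum of irreducible cycles no longer than itself. Also, a closed walk which is not an irreducible cycle is a sum of strictly shorter cycles, since it can be split at any repeated vertex.

Irreducible cycles of $\Gamma$ are induced. Indeed, a chord has length less than 1, while each of the two arcs it cuts off has length at least 1.

The *incidence graph* $I$ has the reflections and the edge groups as vertices. It joins $r$ to $v$ when $r\in G_v$, that is, when $v\in T_r$. Give this edge length $\frac12(1-1/m_v)$, where $m_v$ is the label. By Lemma 2.4, the bases $R$ and $S$ define the same graph $I$ with the same lengths.

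A cycle of $I$ has the form $\gamma=(r_1,v_1,\dots,r_n,v_n)$, where $n\ge3$ by Lemma 2.2(a). Its length is $\sum_i(1-1/m_{v_i})$. Its *polygon* is the closed path in $X$ formed by the geodesic *segments* $[v_{i-1},v_i]\subset T_{r_i}$. The $v_i$ are its *corners*.

Define a graph map $p:E\to I$ by $p(x_r(g))=r$ and $p(v)=v$. Modulo 2, it sends the polygon of $\gamma$ to $\gamma$. For a cycle $C$ of $\Gamma$, we call $p(gC)$ a *chamber cycle*. It has length $\ell(C)$. For $g=1$ we denote it by $\widehat C$.

**Proposition 3.1.** *Let $\gamma$ be an irreducible cycle of $I$. Then $\gamma$ is a sum of chamber cycles of length at most $\ell(\gamma)$. Moreover, there are a disc $D$, tiled by polygonal faces, and a map $D\to X$ with the following properties.*

1. *$\partial D$ maps homeomorphically onto the polygon of $\gamma$.*
2. *Each face maps homeomorphically onto the cone, in some chamber, over a cycle of $\Gamma$. Its vertices map to type 2 vertices, and its sides map to two-edge paths in $E$.*
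3. *Faces sharing a side have chambers $g$ and $gs^k$ with $k\ne0$, where $g\langle s\rangle$ is the type 1 vertex on that side.*
4. *Each corner lies on exactly one face. Every other vertex has label 2, and lies on four faces if it is interior and on two if it is on $\partial D$.*

*Proof.* **Step 1: the polygon is embedded.** Consecutive trees $T_{r_i}$ meet only at their corner. Suppose nonconsecutive trees $T_{r_i},T_{r_j}$ meet at $w$. The path $(r_i,w,r_j)$ in $I$ has length less than 1. Both arcs of $\gamma$ from $r_i$ to $r_j$ have length at least 1. So $\gamma$ is a sum of two shorter closed walks, a contradiction.

**Step 2: Gauss–Bonnet.** Fill the polygon by a reduced van Kampen diagram $D\to X$. By Step 1, $D$ is a disc. Pull back the metric, and write $\theta(w)$ for the total angle at a vertex $w$.

Links of $D$ immerse in links of $X$, so $\theta\ge2\pi$ at interior vertices. The segments are geodesics, so $\theta\ge\pi$ at boundary vertices other than corners. A corner $v_i$ lies on a positive even number of triangles, so $\theta(v_i)\ge\pi/m_{v_i}$.

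All type 0 vertices are interior. Group the triangles around each of them into a *face* $F$. Its boundary maps to $g_FC_F$, where $C_F$ is a closed walk in $\Gamma$ without backtracking. The angle at its centre is $\pi\ell(C_F)$. The Gauss–Bonnet formula rearranges to
$$
\begin{aligned}
\pi(\ell(\gamma)-2)={}&\sum_F\pi(\ell(C_F)-2)+\sum_{\substack{w\text{ interior}\\ \text{of type 1 or 2}}}(\theta(w)-2\pi)\\
&+\sum_{\substack{w\in\partial D\\ \text{not a corner}}}(\theta(w)-\pi)+\sum_i\Big(\theta(v_i)-\frac{\pi}{m_{v_i}}\Big).
\end{aligned}\tag{1}
$$
Every summand is nonnegative, so $\ell(C_F)\le\ell(\gamma)$ for all $F$. Since $\gamma=\sum_Fp(g_FC_F)$, the first assertion follows.

**Step 3: equality.** As $\gamma$ is irreducible, there is a face $F_0$ for which $C_{F_0}$ is an irreducible cycle of length exactly $\ell(\gamma)$. All other summands in (1) therefore vanish.

In particular every other $C_F$ has length 2, the least possible, so it too is an irreducible cycle. Thus all $C_F$ are induced cycles and all faces embed in $X$.

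A face has angle $\pi$ at each type 1 vertex. So such a vertex lies on two faces if it is interior, and on one otherwise. We stop regarding these points as vertices. This gives property 2, and property 3 follows because the diagram is reduced.

A face has angle $\pi/m$ at a vertex labelled $m$. Such a vertex therefore lies on one face if it is a corner, on $m$ faces if it is another boundary vertex, and on $2m$ faces if it is interior.

It remains to show that non-corner vertices have label 2. This is vacuous if there is only one face.

Suppose no face is a triangle. Then every face other than $F_0$ is a square with all labels 2. A vertex with label at least 3 lies only on $F_0$, so it is a corner, as required.

Suppose some face is a triangle. If two faces share a side, their cycles in $\Gamma$ share two consecutive edges. An induced cycle sharing two edges with a triangle equals that triangle. Hence all faces are triangles. We finish by showing that there is then only one.

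**Step 4: counting sign changes.** Suppose there are at least two faces, all triangles. Let $D$ have $\alpha$ interior vertices and $\beta$ boundary vertices. By Euler's formula it has $2\alpha+\beta-2$ faces.

The face at a corner has two boundary sides, and no face has three. So at most $\beta-n$ faces have a boundary side. Since $n\ge3$, at least $2\alpha+1$ faces have three interior sides.

Draw an arrow across each interior side, from the face with chamber $g$ to the face with chamber $gs^k$, where $k>0$. A *switch* is a face together with two of its interior sides whose arrows both enter it or both leave it. The switch is located at the common vertex of these sides. A face with three interior sides has a switch, so there are at least $2\alpha+1$ switches.

We now count switches by location. There are none at corners.

Going around an interior vertex labelled $m$ gives a relation with $2m$ syllables, whose sign changes are the switches at that vertex. By Lemma 2.1(a) there are exactly two.

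At a non-corner boundary vertex, let $g_1,\dots,g_m$ be the successive chambers. They express $g_1^{-1}g_m$ as an alternating word $w$ with $m-1$ syllables. Both boundary sides lie in the same tree, so $g_1sg_1^{-1}=g_ms'g_m^{-1}$. Here $s$ differs from the first letter of $w$, and $s'$ from the last. Thus $sws'^{-1}w^{-1}$ is a cyclically reduced relation with $2m$ syllables.

The two syllables next to $s$ have opposite signs, as do the two next to $s'^{-1}$. This accounts for both sign changes. So $w$ has none, and there is no switch at this vertex.

The total number of switches is therefore $2\alpha$, a contradiction. ∎

**Corollary 3.2.** *If $C$ is irreducible in $\Gamma$, then $\widehat C$ is irreducible in $I$.*

*Proof.* Choose a base vertex in each $T_r$. Map $I\to E$ by sending the edge $(r,v)$ to the path in $T_r$ from the base vertex to $v$. Compose with the projection to $E/A$, which is the subdivided graph $\Gamma$. On cycles modulo 2, this gives a linear map sending each $p(gC')$ to $C'$.

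If $\widehat C$ were a sum of shorter cycles, it would be a sum of shorter irreducible cycles. By Proposition 3.1 it would be a sum of shorter chamber cycles. Applying the linear map contradicts the irreducibility of $C$. ∎

## 4. The separation lemma

Let $R$ and $\Lambda$ be as in Lemma 2.4. Trees and chambers still refer to the complex $X$ of $S$.

For an edge $e=\{a,b\}$ of $\Lambda$, let $v_e=T_a\cap T_b$. Its stabiliser is $\langle a,b\rangle$, so distinct edges give distinct vertices.

A chamber $g$ is *adapted* to $e$ if $g^{-1}eg\subset S$. Adapted chambers exist by Lemma 2.4, and they all belong to the coset $v_e$. If $g$ is one, then by Lemma 2.1(c) the set of all of them is
$$\langle\Delta_e\rangle g=g\langle\Delta\rangle\quad\text{if }m_{ab}\ge3,\qquad\qquad\langle a,b\rangle g\quad\text{if }m_{ab}=2.\tag{2}$$

Fix a pivot $J$ of $\Lambda$. Choose an integer function $h$ on $\{g:g^{-1}Jg\subset S\}$ satisfying $h(\Delta_Jg)=h(g)+1$, as follows. If $J=\{a\}$, take $h=h_a$. If $J$ is an edge, the domain is a single $\langle\Delta_J\rangle$-orbit, and we take any such function.

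The *hinges* of $J$ are the two vertices of $J$ if $J$ is an edge, and the vertices of $N(J)-\{a\}$ if $J=\{a\}$. Each hinge $b$ lies on exactly one edge $d_b$ contained in $N(J)$.

By (2) and Lemma 2.2(b,d), the neighbours of $v_{d_b}$ in $T_b$ are the vertices $x_b(g)$ with $g$ adapted to $d_b$. Two such chambers give the same neighbour exactly when they have the same value of $h$. Write $y_b^k$ for the neighbour with value $k$. Then
$$\Delta_J^{\,j}\,y_b^k=y_{b'}^{k+j},\qquad\text{where } b'=\Delta_J^{\,j}b\Delta_J^{-j}.\tag{3}$$

Let $\partial J$ be the set of edges of $\Lambda$ with exactly one endpoint in $N(J)$. Define $\kappa:\partial J\to\mathbb Z$ as follows.

* If the endpoint of $f$ in $N(J)$ is a hinge $b$, then $\kappa(f)$ is the integer $k$ for which $v_f$ and $y_b^k$ lie in the same component of $T_b-\{v_{d_b}\}$.
* Otherwise $J=\{a\}$, $a\in f$, and $f$ has label at least 3. Put $\kappa(f)=h(g)$ for any $g$ adapted to $f$. This is well defined by (2) and Lemma 2.2(d).

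**Lemma 4.1.** *The value $\kappa(f)$ depends only on the component of $\Lambda-N(J)$ that $f$ meets.*

*Proof.* We claim that for every irreducible cycle $C$ of $\Lambda$, each value of $\kappa$ occurs an even number of times on the edges of $C$ in $\partial J$.

The claim implies the lemma. By linearity it extends to all closed walks. If $f,f'\in\partial J$ meet the same component $U$, form a closed walk from $f$, a path in $U$, $f'$, and a path in $N(J)$. Its only edges in $\partial J$ are $f$ and $f'$, so $\kappa(f)=\kappa(f')$.

To prove the claim, apply Corollary 3.2 **to the basis $R$**. It shows that $\widehat C$ is irreducible in $I$. Then apply Proposition 3.1 **to the basis $S$**, obtaining a disc $D\to X$.

The corners of $D$ are the $v_f$ for edges $f$ of $C$. The chamber of the face at $v_f$ is adapted to $f$. For a vertex $b$ of $C$, let $\sigma_b\subset T_b$ be the corresponding boundary segment.

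Each non-corner vertex has label 2, so the sides at it alternate between two trees. Property 3 and Lemma 2.2(d) give:

> $(*)$ Suppose two faces share a side at a non-corner vertex, and their other sides at that vertex lie in $T_a$. Then their chambers have the same value of $h_a$.

Recall that $C$ is induced. There are three cases.

**Case 1: $J$ is an edge.** If $C$ misses $J$ there is nothing to prove.

Suppose $C$ meets $J$ in one vertex $b$. The vertex $v_J$ is not a corner and has label at least 3, so $v_J\notin\sigma_b$. Hence the two edges of $C$ at $b$ have the same value of $\kappa$.

Otherwise $J$ is an edge of $C$. Let $g$ be the chamber of the face at the corner $v_J$. For both $b\in J$, the segment $\sigma_b$ leaves $v_J$ through $x_b(g)$. So both edges of $C$ adjacent to $J$ have value $h(g)$.

**Case 2: $J=\{a\}$ and $a\in C$.** By $(*)$, all faces along $\sigma_a$ have the same value $k$ of $h$. The set $C\cap N(J)$ is an arc containing $a$, and exactly two edges of $C$ lie in $\partial J$, one in each direction from $a$.

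Let $d=\{a,b\}$ be an edge of $C$, and let $g$ be the chamber at the corner $v_d$. If $d$ has label at least 3, then $d\in\partial J$ and $\kappa(d)=h(g)=k$. If $d$ has label 2, the next edge $f$ lies in $\partial J$. The segment $\sigma_b$ leaves $v_d$ through $x_b(g)$, so $\kappa(f)=k$. Thus both edges have value $k$.

**Case 3: $J=\{a\}$ and $a\notin C$.** Hinges are pairwise nonadjacent. So the edges of $C$ in $\partial J$ fall into disjoint pairs $\{f_b,f_b'\}$, one for each hinge $b$ on $C$.

If $v_{d_b}\notin\sigma_b$, then $\kappa(f_b)=\kappa(f_b')$. If $v_{d_b}\in\sigma_b$, call $b$ *crossed*. In that case $v_{d_b}$ is a non-corner boundary vertex, and $\kappa(f_b),\kappa(f_b')$ are the values of $h$ on its two faces.

Let $L$ be the union of the sides of $D$ that map into $T_a$. These sides are interior, since $a\notin C$. By property 4, $L$ has valence 2 at its interior vertices and valence 1 at its boundary vertices. So it is a disjoint union of circles and arcs.

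An endpoint of an arc on $\sigma_b$ has abelian stabiliser containing $a$ and $b$. Hence $b$ is a hinge and the endpoint is $v_{d_b}$. Conversely, each crossed hinge gives an endpoint. The arcs therefore pair off the crossed hinges.

By $(*)$, $h$ is constant on the faces along the left of an arc, and also on those along its right. So paired hinges contribute the same two values of $\kappa$. This proves the claim. ∎

Since $\Lambda$ is connected, every component $U$ of $\Lambda-N(J)$ now has a well-defined value $\kappa(U)$.

## 5. Proof of Theorem C

A *marking* of $R$ is a choice of adapted chamber $g_e$ for every edge $e$ of $\Lambda$. For $a\in R$, let $H_a\subset T_a$ be the smallest subtree containing the vertices $x_a(g_e)$ for all $e\ni a$. The *complexity* of the marking is $\sum_a|H_a|$, where $|\cdot|$ counts edges.

Twisting preserves the hypothesis on $R$. We may therefore assume that $R$ and its marking have least complexity among all marked bases obtainable from $R$ by twists.

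### Step 1: straightening

Fix a pivot $J$. For each component $U$ of $\Lambda-N(J)$, put $t_U=\Delta_J^{-\kappa(U)}$. *Straightening at $J$* is the following operation.

* Replace each $U$ by $t_UUt_U^{-1}$. This is a sequence of twists.
* If an edge $f$ meets $U$, mark the new edge $t_Uft_U^{-1}$ by $t_Ug_f$.
* Mark each edge $d\subset N(J)$ by $\Delta_J^{-h(g_d)}g_d$.

*Claim: straightening does not increase complexity, and strictly decreases it if $v_{d_b}\in H_b$ for some hinge $b$.*

For $u\in U$, the tree $H_u$ is translated by $t_U$. If $J=\{a\}$, then $H_a$ is unchanged, since $a$ fixes $T_a$. It remains to consider the hinges.

Let $b$ be a hinge and let $k$ be a value of $\kappa$ on an edge at $b$. Let $P_b^k$ be the subtree spanned by $y_b^k$ and the vertices $x_b(g_f)$ with $b\in f\in\partial J$ and $\kappa(f)=k$.

Each $x_b(g_f)$ is adjacent to $v_f$. So $P_b^k$ lies in the component of $T_b-\{v_{d_b}\}$ containing $y_b^k$. The tree $H_b$ meets this component and contains the neighbour $x_b(g_{d_b})$ of $v_{d_b}$. It therefore contains $y_b^k$, and hence $P_b^k$. Thus
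$$\sum_k|P_b^k|\le|H_b|,$$
with strict inequality if $v_{d_b}\in H_b$.

After straightening, the point of $T_{b'}$ marked by $d_{b'}$ is $y_{b'}^0$, for every hinge $b'$. By (3), the tree $\Delta_J^{-k}P_b^k$ contains $y_{b'}^0$, where $b'=\Delta_J^{-k}b\Delta_J^k$. These translates contain all the other new marked points at hinges. So the new hinge trees have at most $\sum_{b,k}|P_b^k|$ edges in total. This proves the claim.

Given an edge $e=\{a,b\}$, apply the claim with $J=e$ if its label is at least 3, and with $J=\{a\}$ if its label is 2. Minimality gives
$$v_e\notin H_b\quad\text{whenever } b\in e.\tag{4}$$

### Step 2: the complexity is zero

By (4), for distinct edges $e,f$ at $a$, the geodesic from $v_e$ to $v_f$ in $T_a$ is
$$[v_e,x_a(g_e)]\cup[x_a(g_e),x_a(g_f)]\cup[x_a(g_f),v_f].\tag{5}$$
Its interior vertices lie in $H_a$.

Let $X'$ be the Deligne complex of $R$, with subgraph $E'$ and trees $T'_r$. Identify the type 2 vertices of $X'$ and $X$ through their stabilisers. Then $T'_r$ and $T_r$ have the same type 2 vertices.

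Define an equivariant map from edges of $E'$ to edges of $E$ by
$$\Phi\big(g[\langle a\rangle,v_e]\big)=g[x_a(g_e),v_e]\qquad(a\in e).$$
It is well defined because $a$ fixes $T_a$. It sends edges of $T'_r$ at a type 2 vertex $v$ to edges of $T_r$ at $v$.

*The map $\Phi$ is injective on these edges.* By equivariance we may take $r=a$ and $v=v_e$, with $e=\{a,b\}$. Put $\delta_e=\Delta_e$ if the label is at least 3, and $\delta_e=b$ otherwise. By Lemma 2.2(b) for $R$, the edges in question are
$$\delta_e^k[\langle a_k\rangle,v_e],\qquad a_k=\delta_e^{-k}a\delta_e^k\in e,\quad k\in\mathbb Z.$$
Their images end at $\delta_e^kx_{a_k}(g_e)=x_a(g_e\delta^k)$. These vertices are distinct by Lemma 2.2(b) for $S$.

Now let $w_0,\dots,w_n$ be the successive type 2 vertices on a geodesic in $T'_r$. By (5), the geodesic $[w_{i-1},w_i]$ in $T_r$ starts and ends with the $\Phi$-images of the two corresponding edges of $T'_r$. By injectivity, the concatenation of these geodesics does not backtrack. Hence:

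> $(**)$ If a type 2 vertex lies between two others in $T'_r$, it lies between them in $T_r$.

Suppose $x_a(g_e)\ne x_a(g_f)$ for two edges $e,f$ at $a$. Then (5) has an interior vertex $w$ of type 2. In $T'_a$, the geodesic from $\langle a\rangle$ to $w$ first visits $v_d$ for some edge $d\ni a$. Exchanging $e$ and $f$ if necessary, assume $d\ne e$.

Then $v_d$ lies on the geodesic from $v_e$ to $w$ in $T'_a$. By $(**)$ it lies on $(v_e,w]$ in $T_a$. So $v_d\in H_a$, contradicting (4). Every $H_a$ is therefore a single vertex.

### Step 3: making the chambers equal

Call a vertex $b\in R$ *settled* if the chambers $g_e$ with $e\ni b$ are all equal. Straighten at a vertex $\{a\}$. The complexity remains zero.

Afterwards, all marking chambers at $a$ lie in one coset $\langle a\rangle g$ and have $h_a=0$. So they are equal, and $a$ is settled.

Previously settled vertices remain settled. For a vertex in a component $U$, all its marking chambers are multiplied by $t_U$. For a settled hinge $b$, every $f\in\partial J$ at $b$ has $\kappa(f)=h(g_{d_b})$. So again all its marking chambers are multiplied by the same element.

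After finitely many straightenings, every vertex is settled. Since the graph is connected, one chamber $g$ marks every edge, so $g^{-1}Rg\subset S$. No proper subset of $S$ generates $A$, as the Coxeter quotient shows. Hence $R=gSg^{-1}$. ∎

## 6. Automorphisms

**Lemma 6.1.** *Let $R$ and $S$ be Artin bases of $A$ whose graphs both belong to (L) or both to (H).*

(a) *They have the same nonabelian edge groups.*

(b) *Every $a\in R$ which is not a leaf is an $S$-reflection or the inverse of one.*

*Proof.* The height homomorphism of $R$ shows that $a$ is not a proper power. So by Lemma 2.2(c), part (b) follows once we know that $a$ fixes more than one point of $X$. Let $e,f$ be distinct edges at $a$.

*Class (L).* Part (a) is Vaskou's theorem that isomorphisms between large-type Artin groups preserve the spherical parabolic subgroups of rank 2 [V1]. This is also the starting point of [V2]. For (b), $a$ fixes the two vertices of $X$ with stabilisers $\langle e\rangle$ and $\langle f\rangle$.

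*Class (H).* We follow Crisp's centraliser method. In hyperbolic type, $X$ is Gromov hyperbolic [Cr, Lemma 5]. So for a hyperbolic element $z$, the factor $Y$ of $\mathrm{Min}(z)=Y\times\mathbb R$ is bounded. The centraliser of $z$ fixes the circumcentre of $Y$, and thus acts by translations on an axis. The kernel of that action is cyclic or trivial, so the centraliser is metabelian. Consequently, *an element whose centraliser contains a nonabelian free group is elliptic.*

This applies to central elements of a nonabelian edge group of $R$. By Lemma 2.3(a), such a group lies in an edge group of $S$. The same holds with the bases exchanged, and (a) follows.

For (b), define $\delta_e,\delta_f$ as in Step 2 of §5. Their squares centralise $a$ and act on the tree $T'_a$ in the Deligne complex of $R$. By Lemma 2.2(b), nontrivial powers of $\delta_e^2$ fix only the vertex $\langle e\rangle$ of this tree, and similarly for $f$. By ping-pong, $\delta_e^2$ and $\delta_f^2$ generate a free group of rank 2. So $a$ is elliptic in $X$.

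Suppose $a$ fixed only one vertex $v$ of $X$. Its centraliser would lie in $G_v$, which would then be nonabelian. By (a), $G_v$ would be an edge group of $R$ containing $a$, and so would fix a vertex of $T'_a$. But $\delta_e^2$ and $\delta_f^2$ have no common fixed vertex there. ∎

### Proof of Theorem B

Let $R\subset A_\Gamma$ be the image of the standard basis of $A_\Lambda$.

Consider an edge $\{a,b\}$ with label at least 3. One endpoint, say $a$, is not a leaf. By Lemma 6.1, $\langle a,b\rangle$ is an edge group of $S$, and $a^\varepsilon$ is a reflection for some $\varepsilon=\pm1$. By Lemma 2.2(b), we can apply Lemma 2.1(d) to the basis $\{a^\varepsilon,b^\varepsilon\}$ of this edge group. There are two possibilities:

* $b^\varepsilon$ is a reflection;
* the label is even, $(aba)^{-\varepsilon}$ is a reflection, and $\mathrm{ht}(b)=-3\varepsilon$.

In the second case $b$ is a leaf, by Lemma 6.1(b). We then apply the inversion $b\mapsto(aba)^{-1}$.

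No leaf lies on an edge labelled 2. So now every element of $R$ is a reflection or the inverse of one, and the sign is constant on each component of $\Lambda_{\ge3}$. Invert the negative components. The resulting basis consists of reflections, so Theorem C twists it into a conjugate of $S$. The resulting bijection with $S$ preserves labels. This gives the factorisation, and with it the isomorphism criterion.

For finite generation, consider the finitely many two-dimensional graphs on the vertex set of $\Gamma$ whose labels occur in $\Gamma$. Between their Artin groups, take the groupoid generated by inversions, graph isomorphisms, conjugations by standard generators, and twists with exponent $\pm1$. It has finitely many objects and generators, so its vertex groups are finitely generated. By the factorisation, its vertex group at $\Gamma$ is $\mathrm{Aut}(A_\Gamma)$. ∎

### Proof of Theorem A

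**Suppose $\Gamma$ is twistless.** We first check that it has no leaf. A leaf $b$ with neighbour $a$ would be a component of $\Gamma-N(\{a\})$. Let $b'$ be another neighbour of $a$. Either $b'\notin N(\{a\})$, or $m_{ab'}=2$. In the latter case $b'$ is not a leaf, so it has a neighbour outside $N(\{a\})$, necessarily different from $b$. Either way $N(\{a\})$ would separate $\Gamma$.

Every twist of a basis with graph $\Gamma$ produces a conjugate of that basis, because $U$ is empty or all of $\Gamma-N(J)$. By the proof of Theorem B,
$$\mathrm{Aut}(A)=\mathrm{Inn}(A)\cdot Q,\qquad Q=(\mathbb Z/2)^c\rtimes\mathrm{Aut}(\Gamma),$$
where $Q$ acts faithfully by signed permutations of $S$.

A central element of $A$ fixes every type 2 vertex. As there are no leaves, it also fixes every vertex $\langle s\rangle$. It therefore lies in $\bigcap_s\langle s\rangle=1$. Thus $\mathrm{Inn}(A)\cong A$ is torsion-free and meets the finite group $Q$ trivially. This gives the stated semidirect product. In class (L) we have $c=1$, so $Q=\mathbb Z/2\times\mathrm{Aut}(\Gamma)$.

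**Suppose some $N(J)$ separates $\Gamma$.** Let $U$ be one component of its complement. Since $\Delta_J^2$ centralises $N(J)$, conjugating $U$ by $\Delta_J^2$ and fixing the other generators defines an automorphism $\tau$.

Consider the function $\kappa$ of §4 for the basis $\tau^n(S)$ and the pivot $J$. By definition, $\kappa(f)=h(g)$ whenever $g^{-1}(f\cup N(J))g\subset S$. So $\kappa$ takes the value $h(\Delta_J^{2n})=h(1)+2n$ on edges meeting $\tau^n(U)$, and the value $h(1)$ on the remaining edges of $\partial J$. Both kinds of edge occur.

If $\tau^n$ is inner, then $\tau^n(S)=gSg^{-1}$ for some $g$, and $\kappa$ is constantly $h(g)$. This forces $n=0$. Hence $\tau$ has infinite order in $\mathrm{Out}(A_\Gamma)$. ∎

**Scope.** For two-dimensional graphs outside (L) and (H), Theorem C describes only the automorphisms that preserve reflections. Theorem B does not extend unchanged to all such graphs, since $F_2\times F_2$, for example, also has transvections.
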